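\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Global endpoint Strichartz estimates on $\R^m\times\T^n$]
{Global endpoint Strichartz estimates on $\R^m\times\T^n$ and decoupling without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Lossless long-time Strichartz estimates on $\R^m\times\T^n$}

Let $m,n\ge1$, let $\T^n$ be any flat torus, and put $\M=\R^m\times\T^n$ and $d=m+n$. We measure functions on $\R\times\M$ by
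\[
\|u\|_{\ell^qL^p}^q:=\sum_{k\in\Z}\|u\|^q_{L^p([k,k+1)\times\M)} .
\]
Our main result is the critical estimate in this norm, with no loss of derivatives.

\begin{theorem}\label{main}
Let $p=p_d:=2(d+2)/d$ and $q=2(d+2)/m$. Then every $f\in L^2(\M)$ satisfies
\begin{equation}\label{Stric}
\|e^{it\Delta}f\|_{\ell^qL^p}\le C_\M\|f\|_{L^2(\M)} .
\end{equation}
\end{theorem}

Barron, Christ and Pausader \cite{BCP} proved the case $m=n=1$ and asked whether \eqref{Stric} holds in general. Theorem \ref{main} answers this in all dimensions. Neither exponent can be improved. Data concentrating at a point show that $p$ cannot be raised, and the data $N^{-m/2}e^{-|x'/N|^2}$, with $x'\in\R^m$ and $N\to\infty$, show that $q$ cannot be lowered.

Testing \eqref{Stric} on tensor products gives a lossless $L^p$ estimate on $\T^n$ with $p>2$. To our knowledge none was available for $n\ge3$. We obtain the full range of such estimates by removing the loss from subcritical decoupling. For a half-open dyadic cube $\theta\subset\R^d$ of side $\delta$, let
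\[
\theta^*:=\{(\omega,\xi):\ \xi\in3\theta,\ |\omega+|\xi|^2|\le\delta^2\}.
\]

\begin{theorem}\label{dec}
Let $d\ge1$ and $2<p<p_d$. Let $\Theta$ be a finite set of dyadic cubes of the same side, and let $f_\theta\in L^p(\R^{1+d})$ have Fourier support in $\theta^*$. Then
\[
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_p^2\le C_{d,p}\sum_{\theta\in\Theta}\|f_\theta\|_p^2 .
\]
\end{theorem}

By periodization, on every flat torus,
\begin{equation}\label{torus}
\|e^{it\Delta}f\|_{L^p([0,1]\times\T^d)}\lesssim\|f\|_{L^2(\T^d)},\qquad 2<p<p_d .
\end{equation}
The question whether \eqref{torus} holds goes back to Bourgain \cite{Bo}, who observed that it fails at $p=p_d$.

The norms $\ell^qL^p$ come from Hani and Pausader \cite{HP}, and the local in time estimate on $\R\times\T$ is due to Takaoka and Tzvetkov \cite{TT}. Bourgain and Demeter \cite{BD} proved the inequality of Theorem \ref{dec} for $2\le p\le p_d$ with constant $C_\eps R^\eps$, when $\Theta$ lies in a cube of side $R\delta$. From this Barron \cite{Ba} deduced \eqref{Stric} with $H^\eps$ in place of $L^2$. Lossless critical estimates on time intervals that shrink with the frequency are in \cite{Qu,CZ}, and the sharp logarithmic loss on $\T^2$ is in \cite{HK}. For $d=1$, \eqref{torus} was recently proved by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} (see also Li and Yung \cite{LY}), and Theorem \ref{dec} by Du \cite{Du}. Those papers use the $L^4$ geometry of the parabola. Our argument instead runs an induction on the number of hyperplanes needed to cover the frequencies, which takes the place of the usual induction on scales.

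With the Christ--Kiselev lemma \cite{CK} and the usual contraction in $L^p_{t,x}$, Theorem \ref{main} gives local well-posedness in $L^2(\M)$ for $i\partial_tu+\Delta u=\pm|u|^{4/d}u$, and global well-posedness for small mass.

We do not settle the following questions.
\begin{enumerate}
\item Does \eqref{torus} hold at $p=p_d$ with the weak $L^p$ norm on the left, as it does for $d=1$ \cite{DFGGL}?
\item Is the best constant in \eqref{Stric} attained?
\end{enumerate}

\section{Proof of Theorem \ref{main}}

Throughout, $r=p/2$ and $z=(t,x)\in\R^{1+d}$. The letters $c$ and $C$ denote small and large positive constants. Functions on $\R\times\M$ are viewed as partially periodic functions on $\R^{1+d}$. They are convolved on $\R^{1+d}$ and integrated over a fundamental domain.

A \emph{family} $f=(f_\theta)_{\theta\in\Theta}$ is a collection as in Theorem \ref{dec}, on $\R^{1+d}$ or on $\R\times\M$, with zero terms omitted. We also write $f$ for its sum, and $\delta$ for the side of its cubes. For $S\subset\Theta$ and dyadic $\sigma\ge\delta$, let $f_S$ be the corresponding subfamily, and let $S_\sigma$ be the set of dyadic cubes of side $\sigma$ containing a member of $S$. A subscript $\tau$ restricts to the cubes $\theta\subset\tau$. Since $\theta^*\subset\tau^*$, the sums $(f_{S,\tau})_{\tau\in S_\sigma}$ form a family, which we call \emph{derived} from $f$.

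For a cube $\tau$ of side $\sigma$ and center $\xi_\tau$, let $w_\tau$ be the probability density proportional to
\[
(1+\sigma^4t^2+\sigma^2|x-2t\xi_\tau|^2)^{-N_0}.
\]
Here $N_0$ is any fixed, sufficiently large exponent. We have
\begin{equation}\label{w}
|f_\tau|^2\lesssim|f_\tau|^2*w_\tau,\qquad w_\theta*w_\tau\lesssim w_\theta\quad(\theta\subset\tau).
\end{equation}
Put
\[
G_\sigma f:=\sum_{\tau\in\Theta_\sigma}|f_\tau|^2*w_\tau,\qquad Z_\sigma f:=\sum_{\tau\in\Theta_\sigma}\|f_\tau\|_p^2,\qquad Gf:=G_\delta f,\qquad Zf:=Z_\delta f,
\]
so that $\|G_\sigma f\|_r\le Z_\sigma f$. By local orthogonality, at each time,
\begin{equation}\label{orth}
\int|f|^2W\,dx\lesssim\sum_{\tau\in\Theta_\sigma}\int|f_\tau|^2W\,dx\qquad\text{if}\quad 0<W(x+y)\lesssim(1+\sigma|y|)^CW(x).
\end{equation}

We use three standard properties of decoupling inequalities. First, they persist when the boxes $\theta^*$ are enlarged by a fixed factor: pass to ancestors and split into $O(1)$ families. Second, they transfer from $\R^{1+d}$ to $\R\times\M$: multiply by a band-limited Schwartz function of the periodic variables, and dilate it to infinity. Third, they localize. Suppose that $\Theta_\sigma$ lies in a cube $Q$ of side $\sigma'$ and decouples with constant $D$. Let $\phi$ be a Schwartz function adapted to
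\[
|t|\le\sigma^{-2},\qquad|x-2t\xi_Q|\le\sigma'\sigma^{-2},
\]
with Fourier support in the dual box, such that $\Phi=|\phi|^p$ has integral $1$. Decoupling $\phi(z-\cdot)f$ gives
\begin{equation}\label{loc}
(|f|^p*\Phi)^{1/r}\lesssim D\sum_{\tau\in\Theta_\sigma}(|f_\tau|^p*\Phi)^{1/r}.
\end{equation}
If $\theta\subset Q$ has side $\lesssim\sigma^2/\sigma'$, then $w_\theta$ varies at most polynomially on the scale of this box. The same holds for square functions built from such $\theta$.

Cubes $\tau_0,\dots,\tau_d$ of side $\sigma$ are \emph{transversal} if no hyperplane passes within $C_*\sigma$ of all their centers. The large constant $C_*$ is dictated by Lemma \ref{heat} below. Given a set $X$ and weights $\mu_\theta>0$, put $F_\theta=\mu_\theta^{-1}|f_\theta|^2*w_\theta$ and
\[
\beta_X(f):=\sup_{z_0,\dots,z_d}\ \sum_{\theta_0,\dots,\theta_d\text{ transversal}}\mu_{\theta_0}\cdots\mu_{\theta_d}\int\min_i\,(\one_XF_{\theta_i})(z+z_i)^r\,dz .
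\]
We call $f$ \emph{normalized} if $\mu(\Theta)\le1$ and $\|f_S\|_p^2\le\mu(S)$ for every $S\subset\Theta$. Derived families, with the induced weights, are then normalized too. Let $\beta^*_X(f)$ be the supremum of $\beta_X$ over them. The next statement is proved in Section \ref{sec:dec}.

\begin{proposition}\label{red}
Let $2<p<p_{d-1}$, where $p_0=\infty$. Every normalized family on $\R^{1+d}$ or on $\R\times\M$ satisfies
\[
\|f\|_{L^p(X)}\lesssim\big(\|Gf\|_{L^r(X)}+\beta_X^*(f)\big)^c .
\]
\end{proposition}

For the rest of this section $p=p_d$. After rescaling, we may assume that each unit cube contains at most one frequency of $\T^n$. Proposition \ref{red} reduces the theorem to a multilinear bound.

\begin{lemma}\label{mult}
Let $\tau_0,\dots,\tau_d$ be transversal cubes of side $N\ge1$. Let $u_i$ be free solutions on $\M$, of unit mass, with frequencies in $\tau_i$, and put $F_i=|u_i|^2*w_{\tau_i}$. Then $\|\min_iF_i\|_{\ell^{q/2}L^r}\lesssim1$.
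\end{lemma}

Indeed, let $u$ be a solution of unit mass, and split it into pieces $u_\theta$ with frequencies in unit cubes. Let $\mu_\theta$ be the mass of $u_\theta$. The pair $(q,p)$ is admissible on $\R^m$ and $q>p$, so $\|u_\theta\|^2_{\ell^qL^p}\lesssim\mu_\theta$. In particular, the best constant $A$ in \eqref{Stric} for frequencies in a given large ball is finite. We may assume $A\ge1$.

Fix $\varphi(t)\sim\langle t\rangle^{-2}$ with Fourier support in $[-1,1]$. Consider the functions $\chi=\sum_kc_k\varphi(\cdot-k)$, where $c_k\ge0$ and $(c_k)$ has norm $1$ in $\ell^{pq/(q-p)}$. We have $\|v\|_{\ell^qL^p}\sim\sup_\chi\|\chi v\|_p$. Hence the family $f_\theta=\chi u_\theta/(CA)$ is normalized, and $\|Gf\|_r\lesssim A^{-2}$. Since $\chi(t+s)\lesssim\langle s\rangle^2\chi(t)$, we can pull $\chi^2$ out of the convolutions with $w_\tau$ at the price of lowering $N_0$ by $2$. Lemma \ref{mult} and H\"older's inequality then give $\beta^*_X(f)\lesssim A^{-p}$ for $X=\R\times\M$. Proposition \ref{red} yields $\|\chi u\|_p\lesssim A^{1-c}$. Thus $A\lesssim A^{1-c}$, uniformly in the ball, which proves Theorem \ref{main}.

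All our multilinear estimates come from the following lemma, proved in Section \ref{sec:heat}. Given transversal unit cubes, give $\R^{1+d}$ the Euclidean structure in which the vectors $(1,2\xi_{\tau_i})$ are orthonormal. Let $\Gamma_T$ be its heat kernel at time $T^2$.

\begin{lemma}\label{heat}
Let $1<r_0<1+1/d$. Let $\rho_i>0$ be smooth bounded functions, and $J_i$ smooth $\R^d$-valued fields, such that
\[
|J_i|\le C'\rho_i,\qquad|(\partial_t+2\xi_{\tau_i}\cdot\nabla_x)\rho_i+\dv_xJ_i|\lesssim T^{-1}\rho_i,\qquad0\le i\le d.
\]
If $C_*$ is large in terms of $d$, $r_0$ and $C'$, then
\[
\Gamma_T*\prod_i\rho_i^{r_0/(d+1)}\lesssim\prod_i(\Gamma_T*\rho_i)^{r_0/(d+1)} .
\]
\end{lemma}

We will majorize $\Gamma_T$ by a multiple of a polynomially decaying probability density $W_T$ of the same scale. This is an admissible weight in \eqref{orth} for $\sigma=1/T$, because $(0,y)$ has length $\lesssim|y|$ in the new structure. The main example for the lemma is the following. Let $U$ be a Hilbert-valued function with Fourier support in a fixed enlargement of $\tau^*$, where $\tau$ is a unit cube. Put $\rho=|U|^2*w_\tau$ and $J=2\,\mathrm{Im}\langle(\nabla_x-i\xi_\tau)U,U\rangle*w_\tau$. Then
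\begin{equation}\label{current}
|J|\lesssim\rho,\qquad(\partial_t+2\xi_\tau\cdot\nabla_x)\rho+\dv_xJ=2\,\mathrm{Im}\langle(i\partial_t+\Delta)U,U\rangle*w_\tau .
\end{equation}

\begin{proof}[Proof of Lemma \ref{mult}]
\emph{Large values.} We use a level set argument as in \cite{Bo}. By Galilean invariance, assume that $u_0$ has frequencies $O(N)$. The kernel of $e^{it\Delta}$, smoothly truncated to such frequencies, is $O(|t|^{-d/2})$ for $|t|\le1/N$, by Poisson summation. This part maps $L^{p'}$ to $L^p$, by interpolation and the Hardy--Littlewood--Sobolev inequality. For $|t|\ge1/N$ the kernel is $O(N^n|t|^{-m/2})=O(N^{d-1/2})$.

Let $E$ be a bounded subset of $\{|u_0|^2>\alpha\}$, and let $\mathcal I=\int_E|u_0|^p$. Testing $TT^*$ on $\one_E|u_0|^{p-2}u_0$ gives
\[
\mathcal I^2\lesssim\mathcal I^{2/p'}+N^{d-1/2}\alpha^{-1}\mathcal I^2 .
\]
Taking $\alpha=CN^{d-1/2}$, we get $\mathcal I\lesssim1$, and hence $\|F_0\one_{F_0>2\alpha}\|_r\lesssim1$. It remains to treat
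\[
H:=\min(2\alpha,F_0,\dots,F_d).
\]

\emph{Intervals.} We claim that, for every interval $I$ of length $T\ge1$,
\begin{equation}\label{interval}
\int_{I\times\M}H^r\lesssim T^{1-m/d}R^{-c},\qquad R:=NT^{1/2}.
\end{equation}
We may assume that $\delta=T^{-1/2}$ is dyadic. Split each $u_i$ into cubes $\theta$ of side $\delta$, and put $G_i=Gu_i$ and $\lambda=T^{-m/2}$. Then $G_i$ does not depend on the periodic variables, $G_i\lesssim\lambda$, and $T\lambda^{r-1}=T^{1-m/d}$.

Let $\omega_I(t)=\langle\mathrm{dist}(t,I)/T\rangle^{-4}$. We need the following form of refined decoupling \cite{GIOW}:
\begin{equation}\label{refined}
\int\omega_I|u_i|^pG_i^{1-r}\lesssim_\eps R^\eps T .
\end{equation}
To prove it, take $Q\subset\tau_i$ of side $\sigma'$ and split it into cubes $\tau$ of side $\sigma\sim(\sigma'\delta)^{1/2}$. By \cite{BD}, \eqref{loc} holds with $D=C_\eps R^\eps$. So H\"older's inequality gives
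\[
(Gu_Q)^{1-r}(|u_Q|^p*\Phi)\lesssim R^{r\eps}\sum_\tau(Gu_\tau)^{1-r}(|u_\tau|^p*\Phi).
\]
Multiply by $\omega_I$ and integrate. All the weights vary polynomially on the scale of $\Phi$, so the convolutions can be dropped on both sides. After $k$ iterations the cubes have side $\lesssim\delta R^{2^{-k}}$, and then $|u_\tau|^2\lesssim R^{d2^{-k}}Gu_\tau$. Conservation of mass gives \eqref{refined}.

Fix a small $\kappa>0$ and let $X_i=\{t\in I,\ G_i\le R^{-\kappa}\lambda\}$. The function $G_i$ changes by a bounded factor under translations in the $R$-fold dilate of the box of $w_{\tau_i}$. Therefore
\[
\one_{X_i}*w_{\tau_i}\lesssim\omega_I\big(\one_{G_i\le CR^{-\kappa}\lambda}+R^{-1}\big).
\]
Since $F_i^r\le|u_i|^p*w_{\tau_i}$, \eqref{refined} shows that the sets $X_i$ contribute acceptably to \eqref{interval}.

At the remaining points all $G_i$ exceed $R^{-\kappa}\lambda$. By transversality, two centers, say those of $\tau_0$ and $\tau_1$, have $\R^m$-components at distance $V\ge C_*N$. Consider two solutions on $\R^m$ of unit mass, with frequencies in $\delta$-cubes at distance $\sim V$. Their product has squared $L^2$ norm $O(\delta^{m-1}/V)$ \cite{Bo2}. Hence $\int G_0G_1\lesssim T^{-(m-1)/2}/V$. Around each remaining point, $G_0G_1\gtrsim R^{-2\kappa}\lambda^2$ on a set of duration $T^{1/2}/V$ and volume $\sim T^{(m+1)/2}/V$. So the times of these points lie in $O(R^{2\kappa})$ intervals $I'$ of length $T/R=RN^{-2}$.

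Apply Lemma \ref{heat} and \eqref{current} to $\rho_i=F_i$, after parabolic rescaling, with $r_0=1+\frac1d-\frac1{4d^2}$ and with the kernel $\Gamma$ of duration $RN^{-2}$. By \eqref{orth} and \eqref{w}, $\Gamma*F_i\lesssim\lambda$. Also $\Gamma*F_i$ has integral $1$ at each time. Thus
\[
\int_{I'\times\M}H^r\lesssim\alpha^{r-r_0}\lambda^{r_0-1}\frac TR=T\lambda^{r-1}\frac{(\alpha/\lambda)^{r-r_0}}R\lesssim T\lambda^{r-1}R^{-1/(4d)},
\]
because $\alpha/\lambda\lesssim R^{d-1/2}$. Taking $\kappa=1/(16d)$ proves \eqref{interval}.

\emph{Arbitrary sets of times.} We use a clustering in the spirit of \cite{Tao}. Let $h_k=\int_{[k,k+1)\times\M}H^r$, and let $E\subset\Z$ have $T$ elements. Put $B=(NT)^\kappa$ for a new small $\kappa$, and cut $\R$ into intervals of length $TB$. At most $B$ of them contain more than $T/B$ points of $E$. By \eqref{interval}, these contribute $O(T^{1-m/d}B^2(NT^{1/2})^{-c})$ to $\sum_Eh_k$.

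Let $E'$ be the rest of $E$, and split $u_0$ into unit cubes $\theta$. By \cite{BD},
\[
h_k^{1/r}\lesssim\|\varphi(t-k)u_0\|_p^2\lesssim N^\eps\sum_\theta\|\varphi(t-k)u_\theta\|_p^2\lesssim N^\eps\sum_\theta\|u_\theta(k)\|_{L^p(\M)}^2 .
\]
In the last step we used that the flow at unit frequency has norm $O(\langle t\rangle^{2/q})$ on $L^p(\R^m)$. From $L^{p'}$ to $L^p$ it has norm $O(\langle t\rangle^{-2/q})$, and $p/q=m/d$. So Minkowski's inequality, $TT^*$ and Young's inequality give
\[
\sum_{E'}h_k\lesssim N^\eps\sup_k\sum_{k'\in E'}\langle k-k'\rangle^{-m/d}
\lesssim N^\eps\big((T/B)^{1-m/d}+T(TB)^{-m/d}\big)\lesssim N^\eps T^{1-m/d}B^{-1/d}.
\]
Choosing $\kappa$ and then $\eps$ small, we obtain $\sum_Eh_k\lesssim T^{1-m/d-c}$. The $T$-th largest of the $h_k$ is therefore $O(T^{-m/d-c})$. Hence $\sum_kh_k^{q/p}\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{dec}}\label{sec:dec}

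We prove a stronger statement by induction on $d$.

\begin{theorem}\label{ind}
For $2<p<p_d$ and $L>0$, every family on $\R^{1+d}$ satisfies
\[
\|f\|_p^2\lesssim Zf,\qquad\|(|f|^2-L\,Gf)_+\|_r\lesssim L^{-c}Zf .
\]
\end{theorem}

For $d=0$ there is only one cube, and this follows from \eqref{w}. From now on $d\ge1$, and we assume the theorem in dimension $d-1$.

A set of cubes of equal side is \emph{$M$-flat} if there are $M$ hyperplanes such that every cube meets one of them. A weighted set of cubes is \emph{$\eta$-spread} if those meeting any one hyperplane have total weight at most $\eta$. We use the same words for families.

Given a finitely supported probability measure $\pi$ on hyperplanes, put
\[
\ell(\tau):=\pi\{H:\ H\cap C_0\tau\ne\emptyset\},\qquad\ell(\R^d):=1,
\]
where $C_0=C_0(d)$ is large. This increases with $\tau$. Recall the $\eps$-net theorem \cite{HW}: for a class of sets of bounded VC dimension, a random sample of size $CK\log K$ meets every set of probability at least $1/K$, with probability at least $1/2$. It implies, for $K\ge2$ and $\ell(Q)>0$, that
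\begin{equation}\label{net}
\text{the cubes $\tau\subset Q$ of a given side with $\ell(\tau)\ge\ell(Q)/K$ form an $O(K\log K)$-flat set.}
\end{equation}
The same holds for their children. In both cases we add $O(1)$ parallel translates of each sampled hyperplane.

The next five lemmas hold for $2<p<p_{d-1}$ and any set $X$, both on $\R^{1+d}$ and on $\R\times\M$. They are proved in Section \ref{sec:red}.

\begin{lemma}\label{flat}
If $f$ is $M$-flat, then $\|f\|_p^2\lesssim M\,Zf$ and $\|(|f|^2-L\,Gf)_+\|_r\lesssim M^2L^{-c}Zf$.
\end{lemma}

\begin{lemma}\label{HL}
Suppose that $\|f_\tau\|_p^2\le\mu_\tau$ for $\tau\in\Theta_\sigma$, where $\sum\mu_\tau\le1$ and $\Theta_\sigma$ is $\eta$-spread. Then $\|G_\sigma f\|_{L^r(X)}\lesssim\eta^c+\|Gf\|_{L^r(X)}$.
\end{lemma}

The function $\ell$ may become small at very different scales for different frequencies. The following two lemmas allow us to work at a common scale.

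\begin{lemma}\label{scale}
There is $C_1\ge1$ with the following property. Let $f$ be normalized, $0<\lambda\le K^{-1}\le1/2$ and $0<\kappa\le1$. Suppose that $\ell\le K^{-1}$ on $\Theta$, and that for all $S\subset\Theta$ and $\sigma\ge\delta$:
\begin{itemize}
\item[(a)] $\|G_\sigma f_S\|_{L^r(X)}\lesssim K^{-C_1}$ if $\ell\le\lambda$ on $S_\sigma$;
\item[(b)] $\|f_S\|_{L^p(X)}\lesssim K^{-\kappa}$ if $\ell\le K^{-1}$ on $S_\sigma$ and $\ell>\lambda$ on $S_{2\sigma}$.
\end{itemize}
Then $\|f\|_{L^p(X)}\lesssim K^{-c\kappa}$.
\end{lemma}

\begin{lemma}\label{scale2}
There is $C_2$ with the following property. Let $f$ be normalized, $K\ge2$, $0<\kappa\le1$, and $\|Gf\|_{L^r(X)}\le K^{-C_2}$. Suppose that $\|f_S\|_{L^p(X)}\lesssim K^{-\kappa}$ whenever some $S_\sigma$ is $K^{C_2}$-flat and $O(K^{-1/d})$-spread. Then $\|f\|_{L^p(X)}\lesssim K^{-c\kappa}$.
\end{lemma}

The last of the five plays the role of the Bourgain--Guth argument \cite{BG}. Its constants involve neither the number of cubes nor their distances.

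\begin{lemma}\label{narrow}
Let $f$ be $M$-flat and $\eta$-spread, with $M\ge2$, $\|f_\theta\|_p^2\le\mu_\theta$ and $\mu(\Theta)\le1$. Then
\[
\int_X|f|^p\lesssim_\eps M^\eps\eta^c+M^{-1}+M^{C_\eps}\beta_X(f),
\]
where $c$ does not depend on $\eps$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{red}]
Suppose that $\|Gf\|_{L^r(X)}+\beta_X^*(f)\le K^{-C}$, with $C$ large and $K\ge2$. Lemma \ref{narrow}, with $M=K^{C_2}$, $\eta\sim K^{-1/d}$ and $\eps$ small, verifies the hypothesis of Lemma \ref{scale2}. So $\|f\|_{L^p(X)}\lesssim K^{-c}$. If there is no such $K$, use $\|f\|_p\le1$.
\end{proof}

Now let $2<p<p_d$ and work on $\R^{1+d}$. Since $r-1<2/d$, we can fix $r_0<\min(r,1+1/d)$ with
\[
\vartheta:=\frac{r_0-1}{r-1}>\frac12 .
\]
The next lemma, proved in Section \ref{sec:heat}, is the ball inflation of Bourgain and Demeter \cite{BD} with an absolute constant.

\begin{lemma}\label{infl}
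Let $f^0,\dots,f^d$ be families of side $\delta$ lying in transversal unit cubes. Put
\[
B(R):=\sup_{\nu_0,\dots,\nu_d}\Big\|\prod_i(G_{1/R}f^i*\nu_i)^{1/(d+1)}\Big\|_r ,
\]
where the $\nu_i$ are probability measures. For dyadic $1\le R\le T\le1/\delta$ with $T\lesssim R^2$,
\[
B(R)\lesssim B(T)^\vartheta\max_i(Z_{1/R}f^i)^{1-\vartheta}.
\]
\end{lemma}

We first obtain decoupling with a small loss in the number of hyperplanes.

\begin{proposition}\label{slab}
If $f$ is $M$-flat, then $\|f\|_p^2\lesssim_\eps M^\eps Zf$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the infimum of the exponents of $M$ for which this holds. By Lemma \ref{flat}, $\gamma\le1$. Suppose that $\gamma>0$. We write $\lessapprox$ for inequalities that hold up to $C_\eps M^\eps$ for every $\eps$.

Let $f$ be $M$-flat with $M$ large and $Zf=1$. Let $\mu_\theta=\|f_\theta\|_p^2$, and let $\pi$ be uniform on the $M$ hyperplanes. Then
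\begin{equation}\label{sub}
\|f_{S,\tau}\|_p^2\lessapprox(M\ell(\tau))^\gamma\mu\{\theta\in S:\theta\subset\tau\}.
\end{equation}
Say that $S$ \emph{gains} if $\|f_S\|_p^2\lessapprox M^{\gamma-c}$, with $c>0$ independent of $M$ and $f$. We will show that $\Theta$ gains, contradicting the definition of $\gamma$.

By \eqref{net}, the set of $\theta$ with $\ell(\theta)\ge M^{-1/2}$ gains, and we discard it. The family $f/(C_\eps M^{\gamma+\eps})^{1/2}$ is normalized. By \eqref{sub}, it satisfies (a) of Lemma \ref{scale} with $\lambda=K^{-A}$, where $A=C_1/\gamma$. In (b), the cubes of $S_\sigma$ with $\ell\le\lambda^2$ gain, by \eqref{net} and \eqref{sub}. Apply that lemma with $K=M^{\eps_0}$, and again with $K=M^{4A\eps_0}$, where $\eps_0$ is fixed below. It then suffices to treat sets $S$ with two scales $\sigma'>\sigma''$ such that
\[
M^{-2A\eps_0}\le\ell\le M^{-\eps_0}\ \text{ on }S_{\sigma'},\qquad M^{-8A^2\eps_0}\le\ell\le M^{-4A\eps_0}\ \text{ on }S_{\sigma''}.
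\]

Let $J$ be a large fixed power of $2$. For $0\le j\le4J$, let $\sigma_j$ be a dyadic number nearest to $\max(\delta,\sigma'(\sigma''/\sigma')^{j/J})$. Splitting $S$ into $(\log M)^{O(J)}$ parts, we may assume that
\[
M^{-e_j}\le\ell<2M^{-e_j}\quad\text{on }S_{\sigma_j},
\]
with $e_j$ nondecreasing. We call $S_{\sigma_j}$ generation $j$. Generation $-\infty$ consists of $\R^d$, and $e_{-\infty}=0$. We have $e_0\ge\eps_0$, $e_J-e_0\ge\eps_0$ and $e_J\le9A^2\eps_0$. We claim that there are $C_3\ge2$ and $0<c_3<1$, independent of $J$ and $\eps_0$, such that
\begin{equation}\label{gain}
\|f_S\|_p^2\lessapprox M^{\gamma-c(e_j-e_i)}
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(I)] $i<j<k<l$, with $l-j\le2^s(k-j)$ and $e_l-e_i\ge C_3\vartheta^{-s}(e_k-e_i)$;
\item[(II)] $0\le i<j<k$, with $k-j\ge j-i$, $e_k<1/2$ and $e_k-e_j\le c_3(e_j-e_i)$.
\end{itemize}

Assume this for the moment. By (I) for $(-\infty,0,J,4J)$, either $S$ gains or $e_{4J}\le36C_3A^2\eps_0$. We fix $\eps_0$ so that this bound equals $1/4$. By (II) for $(0,2J,4J)$, we may assume that $e_{4J}-e_{2J}\ge c_3\eps_0$. Some increment $e_{j+1}-e_j$ with $0\le j<J$ is at least $\eps_0/J$. By (II) for consecutive triples, we may assume that all later increments are at least $c_3^{4J}\eps_0/J$. By pigeonholing, there is $i\in[J,2J-2]$ with $e_{i+2}-e_i\le1/J$. Then (I) applies to $(i,i+1,i+2,4J)$ with $2^s=4J$, provided that
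\[
c_3\eps_0\ge4C_3(2\vartheta)^{-s}.
\]
This holds for large $J$, because $\vartheta>1/2$. So $S$ gains in all cases.

It remains to prove \eqref{gain}. We drop $S$ from the notation, and put $K=M^{e_j-e_i}$ and $V_j=M^{\gamma(1-e_j)}$. By \eqref{net}, decoupling into generation $i$ costs $\lessapprox M^{\gamma e_i}$. So it suffices to show, for each $Q$ of that generation, that
\begin{equation}\label{gainQ}
\|f_Q\|_p^2\lessapprox K^{\gamma-c}V_j\,\mu(Q).
\end{equation}
Inside $Q$, generation $j$ is $O(K\log M)$-flat, again by \eqref{net}.

In case (I), divide $f_Q$ by $(C_\eps M^\eps V_j\mu(Q))^{1/2}$ and $\mu$ by $\mu(Q)$. Apply Lemma \ref{narrow} to generation $j$, with $\eta=1$ and with $\gamma/2$ as the small exponent. It gives \eqref{gainQ} if $\beta\lessapprox K^{-C}$ for a certain $C$. Let $K'=M^{e_k-e_i}\ge K$. For $\tau$ of generation $j$, Lemma \ref{flat} and \eqref{w} give
\[
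F_\tau\lesssim L\mu_\tau^{-1}G_{\sigma_k}f_\tau+b_\tau,\qquad\|b_\tau\|_r\lessapprox K'^2L^{-c}.
\]
Rescale to $\sigma_j=1$, and apply Lemma \ref{infl} $s$ times to a transversal tuple of the families $\mu_\tau^{-1/2}f_\tau$. By \eqref{sub}, all the factors $Z$ are $\lessapprox1$, and
\[
B(1/\sigma_k)\lessapprox B(1/\sigma_l)^{\vartheta^s}\lessapprox M^{-\gamma\vartheta^s(e_l-e_j)}\le K'^{-\gamma(C_3-1)} .
\]
Hence $\beta^{1/r}\lessapprox LK'^{-\gamma(C_3-1)}+K'^2L^{-c}$. We take $L$ to be a large power of $K'$, and then $C_3$ large.

In case (II), repeatedly remove the cubes of generation $j$ that meet a common hyperplane, as long as their weight is at least $K^{-1/2}\mu(Q)$. The removed part is $K^{1/2}$-flat, so it satisfies \eqref{gainQ}. We may therefore assume that generations $j$ and $k$ are $K^{-1/2}\mu(Q)$-spread in $Q$. Since $V_j\ge K^\gamma$, Lemma \ref{HL} gives
\[
\|G_{\sigma_k}f_Q\|_r\lessapprox K^{-c}V_j\mu(Q)+\mu(Q)\lesssim K^{-c'}V_j\mu(Q).
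\]
Since $e_k<1/2$ we have $\sigma_k>\delta$, and so $\sigma_k\lesssim\sigma_j^2/\sigma_i$. Apply \eqref{loc} to generation $j$, with $D\lessapprox K^\gamma$. On its right side, bound $|f_\tau|^2$ by $LG_{\sigma_k}f_\tau$ plus the error of Lemma \ref{flat}. Since $(G_{\sigma_k}f_\tau)^r*\Phi\lesssim(G_{\sigma_k}f_\tau)^r$, taking $L^r$ norms gives
\[
\|f_Q\|_p^2\lessapprox K^\gamma\big(LK^{-c'}+K^{2c_3}L^{-c}\big)V_j\mu(Q).
\]
With $L=K^{c'/2}$ and $c_3$ small, this is \eqref{gainQ}.
\end{proof}

From Proposition \ref{slab} and Lemma \ref{heat} we derive, in Section \ref{sec:heat}, a multilinear form of the second estimate of Theorem \ref{ind}.

\begin{lemma}\label{ML}
Let $f^0,\dots,f^d$ be $M$-flat families of equal side, lying in transversal cubes $\tau_i$, with $Zf^i\le1$. Put $F_i=|f^i|^2*w_{\tau_i}$. Then, for $L\ge1$,
\[
\int\min_i\big(F_i\one_{F_i>LGf^i}\big)^r\lesssim_\eps M^\eps L^{-c},
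\]
where $c$ does not depend on $\eps$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ind}]
We first show that a normalized family satisfies
\begin{equation}\label{key}
\|f\|_{L^p(X)}\lesssim L^{-c},\qquad X:=\{|f|^2>L\,Gf\}.
\end{equation}
Write $L=K^{C_2}$ with $K$ large. Then $\|Gf\|_{L^r(X)}\le K^{-C_2}$. By Lemma \ref{scale2}, it suffices to treat a derived family $g$ that is $K^{C_2}$-flat and $O(K^{-1/d})$-spread. Lemma \ref{HL} gives $\|Gg\|_{L^r(X)}\lesssim K^{-c}$. By Proposition \ref{red}, it remains to prove $\beta^*_X(g)\lesssim K^{-c'}$.

Take a family $(g_{S,\tau})$ derived from $g$, and put $\widetilde G_\tau=\mu_\tau^{-1}Gg_{S,\tau}$, with $G$ taken at the scale of $g$. Then $\sum_\tau\mu_\tau\widetilde G_\tau\le Gg$. With indices modulo $d+1$, and with each function evaluated at its own translate,
\[
\min_i(\one_XF_{\tau_i})^r\le\min_i\big(F_{\tau_i}\one_{F_{\tau_i}>L'\widetilde G_{\tau_i}}\big)^r+L'\sum_i(\one_X\widetilde G_{\tau_i})F_{\tau_{i+1}}^{r-1}.
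\]
Sum over the tuples, and use Lemma \ref{ML} and H\"older's inequality. This gives $\beta_X^*(g)\lesssim K^\eps L'^{-c}+L'K^{-c}$. Taking $L'=K^{c/2}$ and $\eps$ small proves \eqref{key}.

Now let $f$ be any family. Put $\mu_\theta=\|f_\theta\|_p^2$ and $A=\max_S\|f_S\|_p^2/\mu(S)$. Take a maximizing $S$, and scale so that $\mu(S)=1$. Then $A^{-1/2}f_S$ is normalized, and \eqref{key} gives $A\le CL^{-2c}A+L$. Hence $A\lesssim1$, which is the first assertion. The second now follows from \eqref{key}.
\end{proof}

\section{On families covered by few hyperplanes}\label{sec:red}

\begin{proof}[Proof of Lemma \ref{flat}]
It suffices to work on $\R^{1+d}$. Let $M=1$. After a rotation and a Galilean transformation, the hyperplane is $\xi_d=0$. For fixed $x_d$, the functions $f_\theta$ then form $O(1)$ families in dimension $d-1$, with enlarged boxes. Their square functions are $\lesssim Gf$, by \eqref{w}. Apply the induction hypothesis, and then Minkowski's inequality in $x_d$. For general $M$, split $f$ into $M$ families $f_H$ that are $1$-flat. Then use $|f|^2\le M\sum|f_H|^2$, with $L/M$ in place of $L$.
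\end{proof}

\begin{proof}[Proof of Lemma \ref{HL}]
This is a high-low decomposition, as in \cite{GMW}. Let $P$ be a smooth projection to spatial frequencies $|h|\le2\delta$, equal to the identity on $|h|\le\delta$. By \eqref{orth} and \eqref{w},
\[
\sum_\tau\big|P|f_\tau|^2\big|*w_\tau\lesssim Gf.
\]
The function $g_\tau=\mu_\tau^{-1}((1-P)|f_\tau|^2)*w_\tau$ has $\|g_\tau\|_r\lesssim1$. On its Fourier support,
\[
|\omega+2\xi_\tau\cdot h|\lesssim\sigma|h|+\delta^2\lesssim\sigma|h|.
\]
So $g_\tau=T_\tau g_\tau$, where the symbol of $T_\tau$ is a fixed bump function of $(\omega+2\xi_\tau\cdot h)/(\sigma|h|)$, times a smooth cutoff to $|h|\ge\delta/2$. By a linear change of variables and Mikhlin's theorem, the $T_\tau$ are uniformly bounded on $L^s$ for $1<s<\infty$. On $\R\times\M$ we also use de Leeuw's theorem. Hence $(g_\tau)\mapsto\sum\mu_\tau T_\tau g_\tau$ is bounded from $L^s(\mu\times dz)$ to $L^s$.

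For given $(\omega,h)$, only cubes within $O(\sigma)$ of one hyperplane contribute. So the norm for $s=2$ is $O(\eta^{1/2})$, by Cauchy--Schwarz. Interpolation gives $O(\eta^c)$ for $s=r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{scale}]
Let $\sigma(\theta)$ be the side of the largest dyadic cube containing $\theta$ on which $\ell\le K^{-1}$, and put $J=K^{\kappa/3}$. As in \cite{CK}, we divide an ordered set according to mass. List the level sets of $\sigma(\theta)$ in decreasing order, and merge consecutive ones into $O(J)$ groups. This can be done so that each group is a single level set or has weight at most $1/J$.

Let $\sigma_j$ be the least value of $\sigma(\theta)$ in group $j$. By (b), the part of that group whose $2\sigma_j$-cubes have $\ell>\lambda$ contributes $O(K^{-\kappa})$. Let $f_j$ be the rest of the group. It vanishes for a single level set, so $\|f_j\|_p^2\le1/J$ in all cases.

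Fix $j<k$, and put $G_j=G_{\sigma_j}f_j$ and $G_k=G_{\sigma_j}f_k$. The $\sigma_j$-cubes of $f_k$ have $\ell>K^{-1}$. By \eqref{net} and Lemma \ref{flat}, $|f_k|^2\le LG_k+b$ with $\|b\|_r\lesssim K^3L^{-c}$. Therefore
\[
\min(|f_j|^2,|f_k|^2)\le b+L'G_j+LG_k\one_{|f_j|^2>L'G_j}.
\]
By \eqref{orth} with the weight $G_k^r/G_j$, the $r$-th power of the last term has integral at most
\[
\frac{L^r}{L'}\int|f_j|^2\frac{G_k^r}{G_j}\lesssim\frac{L^r}{L'}\int G_k^r\le\frac{L^r}{L'} .
\]
By (a), $\|G_j\|_{L^r(X)}\lesssim K^{-C_1}$. Choose $L$ and then $L'$ to be large powers of $K$, and then $C_1$ large. We obtain $\|\min(|f_j|,|f_k|)\|_{L^p(X)}\lesssim K^{-1}$. Since $|\sum f_j|\le\max|f_j|+\sum_{j<k}\min(|f_j|,|f_k|)$,
\[
\|f\|_{L^p(X)}\lesssim JK^{-\kappa}+J^{1/p-1/2}+J^2K^{-1}\lesssim K^{-c\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{scale2}]
Let $\pi$ be the law of a hyperplane through $d$ centers $\xi_\theta$, drawn independently from $\mu/\mu(\Theta)$. We claim that if $\ell\le\lambda$ on $S_\sigma$, then $S_\sigma$ is $O(\lambda^{1/d})$-spread.

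Let $S'$ be the set of $\theta\in S$ whose $\sigma$-cubes meet a given hyperplane. The projections onto it of any $d+1$ centers from $S'$ are affinely dependent. The center with the largest coefficient in this dependence lies within $O(\sigma)$ of the affine hull of the others. If $C_0$ is large, it follows that $\mu(S')^{d+1}\le(d+1)\lambda\mu(S')$, as claimed.

By \eqref{net} and Lemma \ref{flat}, the cubes with $\ell(\theta)>K^{-1}$ have squared $L^p(X)$ norm $O(LK^{-C_2}+K^3L^{-c})$. This is $O(K^{-2})$ for suitable $L$ and large $C_2$. To the other cubes we apply Lemma \ref{scale}, with $\lambda=K^{-C}$. If $C$ and then $C_2$ are large, (a) follows from the claim and Lemma \ref{HL}. Condition (b) follows from the claim, \eqref{net} and the hypothesis.
\end{proof}

In what follows, $\psi_\theta$ is a standard reproducing kernel. Its Fourier transform equals $1$ on $\theta^*$ and is supported in a fixed enlargement of $\theta^*$, and $|\psi_\theta|\lesssim w_\theta$.

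\begin{proof}[Proof of Lemma \ref{narrow}]
The plan is to attach to most points a list of slabs that contain nearly all the cubes active there, in such a way that the list barely changes along wave packets. The pigeonholing resembles the ball growing of \cite{AP}.

Fix $1<r_-<r<r_+<p_{d-1}/2$, and let $\Psi(s)=\min(s^{r_-},s^{r_+})$. Put
\[
a_\theta=\mu_\theta^{-1}|f_\theta|^2,\qquad I=\sum_\theta\mu_\theta\int\big(\Psi(a_\theta)+\Psi(F_\theta)\big).
\]
We will estimate the measure of $E=X\cap\{|f|>1\}$. A \emph{slab} is the set of cubes whose centers lie within $(d+1)C_*\delta$ of a hyperplane. It is $O(1)$-flat and has weight $O(\eta)$. Given sets $Y_\theta$, let
\[
g=\sum\psi_\theta*(\one_{Y_\theta}f_\theta),\qquad G_Y=\sum\mu_\theta(\one_{Y_\theta}a_\theta)*w_\theta,\qquad I_Y=\sum\mu_\theta\int_{Y_\theta}\Psi(a_\theta).
\]
Split $Y_\theta$ according to whether $a_\theta\le1$. Apply Lemma \ref{flat} with exponents $2r_+$ and $2r_-$ to the two parts, and then H\"older's inequality in $\theta$. This gives
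\begin{align}
|\{|g|>1/3,\ G_Y\le s\}|&\lesssim M^Cs^cI_Y,\label{lev1}\\
|\{|g|>1/3\}|&\lesssim\eta^{r_--1}I_Y\qquad\text{if $Y_\theta=\emptyset$ outside a slab}.\label{lev2}
\end{align}
In the same way, $|E|\lesssim M^CI$.

We use parameters $s_1\gg s_2\gg s_3\gg s_4$. They are negative powers of $M$, chosen in this order. The set where $\sum\mu_\theta F_\theta\one_{F_\theta>s_1/s_2}>s_1$ has measure at most $s_1^{-1}(s_2/s_1)^{r_--1}I\le M^{-1}I$. We remove it from $E$.

\emph{The lists.} Slabs have bounded VC dimension. By Dudley's covering bound \cite{Dud}, there is a set $\cH$ of $O(s_2^{-C})$ slabs such that every slab differs from one of them by weight at most $s_2$.

Suppose that the transversal tuples in a set $\cA\subset\Theta$ have product weight at most $cs_2^{3(d+1)}$. We claim that $\mu(\cA\setminus H)\le2s_2$ for some $H\in\cH$. We may assume $\mu(\cA)\ge s_2$, and draw $Cs_2^{-2}$ random cubes from $\cA$. With probability greater than $1/2$, the sample contains no transversal tuple. It then lies in a slab, because its centers have barycentric coordinates in $[-1,1]$ with respect to a simplex of maximal volume. (If that volume is zero, they lie in a hyperplane.) By the $\eps$-net theorem, with probability at least $1/2$, every slab containing the sample misses weight at most $s_2$ of $\cA$. This proves the claim.

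Let $P=\sum\mu_\theta w_\theta*w_\theta$ and $\Pi=\sum_{k\ge0}2^{-k}P^{*k}$, a measure of mass at most $2$. Put
\[
X_\theta=X\cap\{F_\theta>s_1\},\qquad h_\theta=\Pi*\one_{X_\theta}.
\]
Then $h_\theta\ge\one_{X_\theta}$ and $P*h_\theta\le2h_\theta$. Fix a constant $k_0$ with $\#\cH\le M^{k_0\eps/2}$. For $0\le k\le k_0$, define
\[
\cA_k(z)=\{\theta:\ h_\theta(z)\ge s_4^k\},\qquad\cH_k(z)=\{H\in\cH:\ \mu(\cA_k(z)\setminus H)\le(k_0+2-k)s_2\}.
\]
The lists $\cH_k(z)$ decrease with $k$. By the claim, $\cH_{k_0}(z)$ is nonempty outside a set of measure $O(M^{C_\eps}\beta_1)$, where
\[
\beta_1=\sum_{\text{transversal}}\mu_{\theta_0}\cdots\mu_{\theta_d}\int\prod_ih_{\theta_i}.
\]
We remove this set from $E$ too. By pigeonholing, there are $k<k_0$, $\nu\ge1$ and $E'\subset E$ with $|E|\lesssim|E'|\log M$, such that
\[
\nu\le\#\cH_{k+1}(z)\le\#\cH_k(z)\le2M^{\eps/2}\nu\qquad(z\in E').
\]
Put $E_H=\{z\in E':H\in\cH_{k+1}(z)\}$, so that $\nu|E'|\le\sum_H|E_H|$.

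\emph{Stability of the lists.} Call a pair $(z_1,z_2)\in E'\times E'$ \emph{bad} if $\mu(\cA_k(z_1)\setminus\cA_{k+1}(z_2))>s_2$. For all other pairs, $\cH_{k+1}(z_2)\subset\cH_k(z_1)$. From $P*h_\theta\le2h_\theta$ we get
\[
\int P(z_2-z_1)\,\mu\big(\cA_k(z_1)\setminus\cA_{k+1}(z_2)\big)\,dz_1\le2s_4 .
\]
Hence $b_\theta(z):=\iint_{\text{bad}}w_\theta(z-z_1)w_\theta(z-z_2)\,dz_1dz_2$ satisfies
\begin{equation}\label{bad}
\sum\mu_\theta\int b_\theta\le2s_4s_2^{-1}|E'|\le s_3^3|E'|.
\end{equation}
Let $Y_{H,\theta}=\{w_\theta*\one_{E_H}\ge s_3,\ b_\theta<s_3^2\}$. We claim that
\begin{equation}\label{overlap}
\sum_H\one_{Y_{H,\theta}}\le2M^{\eps/2}\nu .
\end{equation}
Let $z$ belong to one of these sets, and use the measure $w_\theta(z-\cdot)$. The set $E'$ has measure at least $s_3$, so there is $z_1\in E'$ whose bad partners have measure less than $s_3$. If $z\in Y_{H,\theta}$, then $E_H$ contains a point that is not a bad partner of $z_1$. Thus $H\in\cH_k(z_1)$, which proves \eqref{overlap}.

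\emph{Conclusion.} For each $H$, write $f=g_1+g_2+g_3$, where
\[
g_1=\sum_{\theta\in H}\psi_\theta*(\one_{Y_{H,\theta}}f_\theta),\quad g_2=\sum_{\theta\notin H}\psi_\theta*(\one_{Y_{H,\theta}}f_\theta),\quad g_3=\sum_\theta\psi_\theta*(\one_{Y_{H,\theta}^c}f_\theta).
\]
At each point of $E_H$, one of the $|g_i|$ exceeds $1/3$. By \eqref{lev2} and \eqref{overlap}, the terms $g_1$ contribute $O(\eta^cM^{\eps/2}\nu I)$ to $\sum_H|E_H|$.

On $E_H$ we have $\sum_{\theta\notin H}\mu_\theta F_\theta\le s_1+(s_1/s_2)(k_0+2)s_2+s_1$. By \eqref{lev1} and \eqref{overlap}, the terms $g_2$ contribute $O(M^Cs_1^c\nu I)$. This is $O(M^{-2}\nu I)$ by the choice of $s_1$.

For $g_3$, let $v_\theta=\one_{Y^c_{H,\theta}}(w_\theta*\one_{E_H})\le1$. With respect to $\mu\times dz$, this function has integral at most $|E'|$. By \eqref{bad}, it is less than $s_3$ outside a set of measure $s_3|E'|$. By H\"older's inequality with exponents $r_\pm$, the function $G_Y$ attached to $g_3$ satisfies
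\[
\int_{E_H}G_Y=\sum\mu_\theta\int a_\theta v_\theta\lesssim s_3^c(I+|E'|)\lesssim M^Cs_3^cI.
\]
Markov's inequality and \eqref{lev1} now give $|E_H\cap\{|g_3|>1/3\}|\lesssim M^Cs_3^{c'}I$. The sum over $H\in\cH$ is $O(M^{-2}I)$ by the choice of $s_3$. Altogether,
\[
|X\cap\{|f|>1\}|\lesssim(M^\eps\eta^c+M^{-1})I+M^{C_\eps}\beta_1 .
\]
Apply this to $\alpha^{-1/2}f$, and integrate against $\alpha^{r-1}d\alpha$. The integral of $I$ is $O(\sum\mu_\theta\int a_\theta^r)=O(1)$. Since $\Pi$ depends neither on $\alpha$ nor on the tuple, the integral of $\beta_1$ is $O(s_1^{-r}\beta_X(f))$.
\end{proof}

\section{On densities transported in transversal directions}\label{sec:heat}

Lemma \ref{heat} is a perturbed Loomis--Whitney inequality below the endpoint. The use of heat flow for such inequalities is due to Bennett, Carbery and Tao \cite{BCT}. Related inequalities for fields with controlled divergence appear in \cite{Se,DP}.

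\begin{proof}[Proof of Lemma \ref{heat}]
We use the orthonormal basis $e_i=(1,2\xi_{\tau_i})$, and all derivatives refer to it. The simplex of centers has all its heights at least $C_*$. So its barycentric coordinates have gradients at most $1/C_*$, and $(0,y)$ has length $O(|y|/C_*)$. The hypotheses thus become
\[
|\dv(\rho_i(e_i+b_i))|\lesssim\rho_i/T,\qquad|b_i|\le\eps,
\]
where $\rho_ib_i=(0,J_i)$ and $\eps$ is as small as we wish. Both conditions persist when $\rho_i$ and $\rho_ib_i$ evolve by the heat equation. Let $\mathcal L=\partial_s-\Delta$ be the heat operator.

Put $\alpha=r_0/(d+1)<1/d$. For a large $\Lambda\le1/\eps$, define
\[
\psi_i=\rho_i(1-\Lambda|b_i|^2)\sim\rho_i,\qquad a_i=\nabla\log\psi_i,\qquad\Omega=\prod_i\psi_i^\alpha .
\]
A computation gives $\mathcal L(\rho_i|b_i|^2)=-2\rho_i|\nabla b_i|^2$. Therefore
\begin{equation}\label{super}
\frac{\mathcal L\Omega}{\alpha\Omega}\ge2\Lambda\sum_i|\nabla b_i|^2+\sum_i|a_i|^2-\alpha\Big|\sum_ia_i\Big|^2 .
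\end{equation}
We have $\nabla\log\rho_i=a_i+O(|\nabla b_i|)$, uniformly in $\Lambda$. So the divergence condition gives
\[
|a_i\cdot e_i|\le\eps|a_i|+C_d|\nabla b_i|+O(1/T).
\]
Choose $d<d'<1/\alpha$. In the $k$-th coordinate of $\sum a_i$, separate the term $i=k$ from the other $d$ terms. By Cauchy--Schwarz,
\[
\Big|\sum_ia_i\Big|^2\le d'\sum_i|a_i|^2+C_{d'}\sum_i|a_i\cdot e_i|^2 .
\]
If $\Lambda$ is large and then $\eps$ is small, \eqref{super} gives $\mathcal L\Omega\ge-CT^{-2}\Omega$. The maximum principle on $0\le s\le T^2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{infl}]
Let $\varrho=r/r_0$. For $\tau\subset\tau_i$ of side $1/R$, put
\[
h_\tau=|f^i_\tau|^2*w_\tau*\nu_i,\qquad b_\tau=(\Gamma_T*h_\tau^\varrho)^{1/\varrho}.
\]
We have $|(\partial_t+2\xi_\tau\cdot\nabla_x)h_\tau|\lesssim R^{-2}h_\tau$. So for fixed $z_0$, Lemma \ref{heat} applies to
\[
\rho_i=\sum_{\tau\subset\tau_i}b_\tau(z_0)^{1-\varrho}h_\tau^\varrho,\qquad J_i=\sum_{\tau\subset\tau_i}2(\xi_\tau-\xi_{\tau_i})\,b_\tau(z_0)^{1-\varrho}h_\tau^\varrho .
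\]
Here $\Gamma_T*\rho_i(z_0)=\sum b_\tau(z_0)$, and $(\sum h_\tau)^\varrho\le(\sum b_\tau(z_0))^{\varrho-1}\rho_i$ by H\"older's inequality. Hence, at every point,
\[
\Gamma_T*\prod_i\Big(\sum_{\tau\subset\tau_i}h_\tau\Big)^{r/(d+1)}\lesssim\prod_i\Big(\sum_{\tau\subset\tau_i}b_\tau\Big)^{r/(d+1)} .
\]
Since $1/\varrho=\vartheta+(1-\vartheta)/r$,
\[
\sum b_\tau\le\Big(\sum\Gamma_T*h_\tau\Big)^\vartheta\Big(\sum(\Gamma_T*h_\tau^r)^{1/r}\Big)^{1-\vartheta}.
\]
The first sum on the right is $\lesssim G_{1/T}f^i*W_T*\nu_i$, by \eqref{orth} and \eqref{w}. The second has $L^r$ norm at most $Z_{1/R}f^i$. Integrate and apply H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ML}]
Rescale so that the $\tau_i$ are unit cubes and the families have side $1/R$. Let $G_i=Gf^i$. Let $E_\alpha$ be the set where $F_i>\max(\alpha,LG_i)$ for all $i$. We must bound $\int\alpha^{r-1}|E_\alpha|\,d\alpha$. By Proposition \ref{slab}, the points where some $F_i>L^{1/2}\alpha$ contribute $O(M^\eps L^{-r/2})$. On the rest of $E_\alpha$,
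\[
G_i\le\lambda:=\alpha L^{-1/2}.
\]

Put $\mu_\theta=\|f_\theta\|_p^2$ and $a_\theta=|f_\theta|^2/\mu_\theta$. For a small $\kappa$, let
\[
g^i=\sum_{\theta\subset\tau_i}\psi_\theta*(f_\theta\one_{a_\theta>\kappa\alpha}),\qquad G_i'=\sum_{\theta\subset\tau_i}(|f_\theta|^2\one_{a_\theta>\kappa\alpha})*w_\theta\le G_i .
\]
Fix $r_+\in(r,p_d/2)$. Proposition \ref{slab} with exponent $2r_+$ gives
\[
\big|\{|f^i-g^i|^2*w_{\tau_i}>\alpha/4\}\big|\lesssim M^\eps\alpha^{-r_+}\sum\mu_\theta\int_{a_\theta\le\kappa\alpha}a_\theta^{r_+}.
\]
So these sets contribute $O(M^\eps\kappa^{r_+-r})$. On the remaining part $E_\alpha'$ of $E_\alpha$, we have $|g^i|^2*w_{\tau_i}\ge\alpha/4$ for all $i$.

Let $\mathcal S=i\partial_t+\Delta$. There is $C$ such that $|\mathcal S^k\psi_\theta|\lesssim(CR^{-2})^kw_\theta$, uniformly in $k$. Consider the $\ell^2$-valued function
\[
U_i=\big((R/2C)^k\mathcal S^kg^i\big)_{k\ge0}.
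\]
It satisfies $|U_i|\ge|g^i|$ and $|\mathcal SU_i|\lesssim|U_i|/R$, and its pieces satisfy $\sum_\theta|U_{i,\theta}|^2*w_{\tau_i}\lesssim G_i'$. The cutoff $\chi_i=(1+G_i/\lambda)^{-1}$ satisfies
\[
|\nabla_x\chi_i|+|(\partial_t+2\xi_{\tau_i}\cdot\nabla_x)\chi_i|\lesssim\chi_i/R .
\]
Multiply the density and the current of $U_i$ in \eqref{current} by $\chi_i$. Then Lemma \ref{heat} applies with $T=R$ to $\rho_i=\chi_i(|U_i|^2*w_{\tau_i})$, and $\rho_i\ge\alpha/8$ on $E'_\alpha$. By \eqref{orth},
\[
\Gamma_R*\rho_i\lesssim W_R*(\chi_iG_i')\le\lambda.
\]
Hence
\[
\alpha^{r_0}|E_\alpha'|\lesssim\sum_i\int(\Gamma_R*\rho_i)^{r_0}\lesssim\lambda^{r_0-1}\sum_\theta\mu_\theta\int_{a_\theta>\kappa\alpha}a_\theta .
\]
The sets $E_\alpha'$ therefore contribute $O(L^{-(r_0-1)/2}\kappa^{1-r})$. We conclude by taking $\kappa$ to be a small negative power of $L$.
\end{proof}

\begin{thebibliography}{99}
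\bibitem{AP} B. Awerbuch and D. Peleg, \emph{Sparse partitions}, Proc. 31st FOCS (1990).
\bibitem{Ba} A. Barron, \emph{On global-in-time Strichartz estimates for the semiperiodic Schr\"odinger equation}, Anal. PDE 14 (2021).
\bibitem{BCP} A. Barron, M. Christ and B. Pausader, \emph{Global endpoint Strichartz estimates for Schr\"odinger equations on the cylinder $\R\times\T$}, arXiv:2006.15042.
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{Bo2} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).
\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. 182 (2015); and \emph{A study guide for the $\ell^2$ decoupling theorem}, Chinese Ann. Math. Ser. B 38 (2017).
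\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{CZ} X. Cen and Z. Zhang, \emph{Sharp critical Strichartz estimates for a resonant hyperbolic Schr\"odinger flow on the 3D waveguide}, arXiv:2609.30437.
\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.
\bibitem{DP} G. De Philippis and A. Pigati, \emph{Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, arXiv:2601.10647.
\bibitem{Du} J. Du, \emph{Parabola decoupling inequalities with constant loss}, arXiv:2612.14426.
\bibitem{Dud} R. M. Dudley, \emph{Central limit theorems for empirical measures}, Ann. Probab. 6 (1978).
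\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).
\bibitem{HP} Z. Hani and B. Pausader, \emph{On scattering for the quintic defocusing nonlinear Schr\"odinger equation on $\R\times\T^2$}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{HW} D. Haussler and E. Welzl, \emph{$\eps$-nets and simplex range queries}, Discrete Comput. Geom. 2 (1987).
\bibitem{HK} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\T^2$}, Forum Math. Pi 12 (2024).
\bibitem{LY} Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.
\bibitem{Qu} C. Quinn, \emph{Lossless Strichartz estimates on rectangular tori over short time intervals}, arXiv:2601.09895.
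\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{TT} H. Takaoka and N. Tzvetkov, \emph{On 2D nonlinear Schr\"odinger equations with data on $\R\times\T$}, J. Funct. Anal. 182 (2001).
\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).
\end{thebibliography}
\end{document}
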